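\documentclass{article}

\usepackage{amsmath,amssymb}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Ahat}{\widehat{A}}
\newcommand{\Chat}{\widehat{C}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\Th}{\operatorname{Th}}

\usepackage{amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\begin{document}

\title{Mal'cev clones, Young diagrams,\\
  and the antichain condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
  Let $A$ be a finite set.  Aichinger, Mayr and McKenzie proved that
  there is no infinite descending chain of clones on $A$ containing a
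  Mal'cev operation.  We prove that there is no infinite antichain of
  such clones either.  More generally, a finite algebra has an edge
  term if and only if the clonoids from each finite set into it are
  well partially ordered by inclusion.  It follows that the variety
  generated by a finite algebra with an edge term has no infinite
  antichain of subvarieties.  The proof combines an induction on Young
  diagrams with the Graham/Rothschild Theorem.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

\emph{Clone theory} classifies algebraic structures by the operations
which their terms define.  A \emph{clone} on a set $A$ is a set of
finitary operations on $A$ which contains the projections and is
closed under composition.  A general account of the subject is
\cite{lau}.  Our concern is with finiteness conditions in the lattice
of clones on a finite set.

Let $A$ be finite.  If $|A|\ge3$, the lattice of clones on $A$
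contains a copy of the power set of the integers \cite{ym}.  The
situation is better for \emph{Mal'cev clones}, i.e., clones containing
an operation $p$ such that
\[
p(x,y,y)=p(y,y,x)=x.
\]
The term operations of any group, ring, module or loop form such a
clone.  The \emph{Aichinger/Mayr/McKenzie Theorem} \cite{amm}, which
extends \cite{aichinger}, says that there is no infinite descending
chain of Mal'cev clones on $A$, and that there are only countably many
such clones.  Infinite ascending chains do exist
\cite{bulatov,idziak}.  For instance, let $Z_n$ be the clone on
$\ZZ/4\ZZ$ generated by addition and $2x_1\cdots x_n$.  Then
$Z_1\subsetneq Z_2\subsetneq\cdots$, so $\bigcup_nZ_n$ is not finitely
generated.

These results leave one basic question about the ordering unanswered.
\emph{Is there an infinite antichain of Mal'cev clones on some finite
  set?}  To our knowledge the question is due to Aichinger and has
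remained open.  Antichains can be ruled out in special situations
where a complete classification is available, as in
\cite{bulatov,cl,kreinecker}, but we know of no general result.

We shall prove that the answer is no.  The same argument applies to
the clonoids of Aichinger and Mayr \cite{am}, and to edge operations
in place of Mal'cev operations.  For clonoids we obtain an exact
criterion: the antichain condition holds for all finite sources if and
only if the target algebra has an edge term.  As applications we
obtain the antichain condition for the subvarieties of a finitely
generated variety with an edge term, and for the subfunctors of a
finitely generated functor between vector spaces over finite fields.

Part of our argument resembles the analysis by Hatzikiriakou and Simpson \cite{hs} of
the Formanek/Lawrence Theorem on the group algebra of the infinite
symmetric group.  They represent ideals by closed sets of Young
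diagrams.  They observe that excluding one diagram confines the
remaining ones to a simpler region, they measure diagrams by ordinals
below $\omega^\omega$, and they deduce chain and antichain conditions
for ideals from the combinatorics of closed sets
\cite[Lemmas 2.1 and 2.2, Theorem 6.1]{hs}.  We work with
the closed sets of words which are attached to a clone in \cite{amm}.
Excluding one word from a region confines the remaining words to
finitely many simpler regions.  The complexity of a region is a Young
diagram, and it decreases as in Figure \ref{fig:step}.

\begin{figure}[htb]
  \[
  \begin{array}{l}
    \square\square\square\\[-5pt]\square\square
  \end{array}
  \quad\longrightarrow\quad
  \begin{array}{l}
    \square\square\\[-5pt]\square\square\\[-5pt]\square\square
  \end{array}
  \]
  \caption{One row is replaced by shorter rows.  The associated
    ordinal falls from $\omega^2+\omega$ to $\omega\cdot3$.}
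  \label{fig:step}
\end{figure}

There is, however, an obstacle which does not arise in \cite{hs}.
There an ideal is determined by its closed set.  The closed sets
attached to a clone are only guaranteed to distinguish it from clones
comparable to it, in the way that leading monomials distinguish nested
polynomial ideals.  This is enough for chains but not for antichains,
as the maximal ideals of $\FF_2[x]$ show.  Our new step is to realize
each region of words by a single finite object, which we call a
\emph{scheme}.  The operations $2x_1\cdots x_n$ above illustrate the
idea: their arities are unbounded, but all of them are given by one
rule, which looks only at the set of values of the arguments.  We
prove that every Mal'cev clone is generated by finitely many rules of
a similar kind.  The schemes belonging to a clone themselves form a
clonoid on a larger finite set, and a compactness argument there
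finishes the proof.  The schemes are obtained from a Ramsey theorem,
in the spirit of the canonical functions of \cite{bpt}.

We write $\NN=\{1,2,\ldots\}$ and $[n]=\{1,\ldots,n\}$.  The letter
$A$ always denotes a nonempty finite set with a fixed linear ordering.
A \emph{word} $w\in A^n$ is regarded as a function $[n]\to A$, its
length is $|w|=n$, and $A^+=\bigcup_{n\in\NN}A^n$.  Words of equal
length are compared by the lexicographic ordering $<$.  Given
$\rho:[m]\to[n]$, we write $w\rho$ for $w\circ\rho\in A^m$.  The
letter $\bB$ denotes a finite algebra with universe $B$.  Constants
are treated as unary operations.

A partial ordering is a \emph{well partial ordering} if every infinite
sequence $x_1,x_2,\ldots$ in it has $x_i\le x_j$ for some $i<j$.
Equivalently, it has no infinite descending chain and no infinite
antichain.

In \S\ref{sec:words} we describe the closed sets of words, and in
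\S\ref{sec:forks} we attach such sets to clonoids.  The results of
these two sections are known, and we include short proofs.  In
\S\ref{sec:schemes} we prove finite generation by schemes.  The main
theorem and its applications are in \S\ref{sec:main}.  In
\S\ref{sec:edge} we pass from Mal'cev terms to edge terms and show
that no further weakening is possible.  We close in
\S\ref{sec:future} with two questions.

\section{Closed sets of words}
\label{sec:words}

In this section we decompose each closed set of words into finitely
many regions of a standard form.

\begin{dfn}
  \label{dfn:rigid}
  A map $\sigma:[m]\to[n]$ is \emph{rigid} if it is surjective and
  \[
  \min\sigma^{-1}(1)<\cdots<\min\sigma^{-1}(n).
  \]
  Composites of rigid maps are rigid.  For $v,w\in A^+$ we write
  $v\preceq w$ if $w=v\sigma$ for some rigid $\sigma$.  This is a
  partial ordering.  A set $U\subseteq A^+$ is \emph{closed} if
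  $v\preceq w\in U$ implies $v\in U$.
\end{dfn}

\begin{lem}
  \label{lem:rigid}
  Let $v\in A^n$.
  \begin{enumerate}
  \item If $\sigma:[m]\to[n]$ is rigid, $x\in A^n$ and $x<v$, then
    $x\sigma<v\sigma$.
  \item If $w$ results from $v$ by inserting a letter to the right of
    an occurrence of the same letter, then $v\preceq w$.
  \end{enumerate}
\end{lem}

\begin{proof}
  If $x$ and $v$ first differ at position $j$, then $x\sigma$ and
  $v\sigma$ first differ at position $\min\sigma^{-1}(j)$.  This gives
  part 1.  For part 2, let $\sigma$ send each old position to its
  place in $v$, and the new position to the place of the earlier
  occurrence.
\end{proof}

\begin{dfn}
  \label{dfn:pattern}
  Put $d=|A|$.  For each nonempty $\Sigma\subseteq A$ fix a word
  $u_\Sigma\in A^d$ whose set of letters is exactly $\Sigma$.
  \begin{enumerate}
  \item A \emph{pattern} is a nonempty finite sequence $P$ of
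    \emph{letters} $a\in A$ and \emph{stars} $\Sigma^*$, where
    $\emptyset\ne\Sigma\subseteq A$.  We require that, for each star
    $\Sigma^*$, all elements of $\Sigma$ occur as letters of $P$ to
    the left of that star.
  \item $L(P)\subseteq A^+$ is the set of words obtained by replacing
    each star $\Sigma^*$ by a possibly empty word over $\Sigma$.  For
    $N\in\NN$, the word $w_N(P)\in L(P)$ is obtained by replacing each
    star $\Sigma^*$ by $u_\Sigma^N$, the concatenation of $N$ copies
    of $u_\Sigma$.
  \item The \emph{diagram} of $P$ is the Young diagram with one row of
    length $|\Sigma|$ for each star $\Sigma^*$.  If the row lengths
    are $r_1\ge\cdots\ge r_s$, we put
    \[
    \alpha(P)=\omega^{r_1-1}+\cdots+\omega^{r_s-1}<\omega^\omega,
    \]
    with $\alpha(P)=0$ if there are no stars.  This is the
    correspondence between diagrams and ordinals of \cite[Lemma
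    2.2]{hs}.
  \end{enumerate}
\end{dfn}

\begin{lem}
  \label{lem:cofinal}
  If $w\in L(P)$ and $N\ge|w|$, then $w\preceq w_N(P)$.  Hence a
  closed set which contains $w_N(P)$ for infinitely many $N$ includes
  $L(P)$.
\end{lem}

\begin{proof}
  The factor of $w$ which replaces a star $\Sigma^*$ is a subsequence
  of $u_\Sigma^N$.  So $w_N(P)$ is obtained from $w$ by inserting
  elements of $\Sigma$ into these factors.  By the requirement on
  patterns, Lemma \ref{lem:rigid} applies to each insertion.
\end{proof}

\begin{lem}
  \label{lem:confine}
  Let $U$ be closed, and suppose $L(P)\not\subseteq U$.  Then $U\cap
  L(P)$ is covered by finitely many sets $L(P')\subseteq L(P)$ with
  $\alpha(P')<\alpha(P)$.
\end{lem}

\begin{proof}
  By Lemma \ref{lem:cofinal} fix $N$ with $w_N(P)\notin U$.  Let $w\in
  U\cap L(P)$, and factor $w$ according to $P$.  If the factor
  replacing each star $\Sigma^*$ had $u_\Sigma^N$ as a subsequence, we
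  would have $w_N(P)\preceq w$ by Lemma \ref{lem:rigid}, which is
  impossible.  So for some star $\Sigma^*$ the corresponding factor
  does not have $u_\Sigma^N=b_1\cdots b_{dN}$ as a subsequence.
  Matching $b_1,b_2,\ldots$ as early as possible, we see that this
  factor has the form
  \[
  (\Sigma\setminus\{b_1\})^*\,b_1\,(\Sigma\setminus\{b_2\})^*\,b_2
  \cdots b_{j-1}\,(\Sigma\setminus\{b_j\})^*
  \]
  for some $j\le dN$.  Substitute this expression for the star,
  omitting any stars over the empty set.  The result is a pattern $P'$
  with $w\in L(P')\subseteq L(P)$, and there are only finitely many
  possibilities for $P'$.  In the diagram, one row has been replaced
  by finitely many shorter rows, so $\alpha(P')<\alpha(P)$.
\end{proof}

\begin{thm}
  \label{thm:words}
  Every closed subset of $A^+$ is a finite union of sets $L(P)$.
  There is no infinite descending chain of closed subsets of $A^+$.
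\end{thm}

\begin{proof}
  Let $U$ be closed.  By Lemma \ref{lem:confine} and induction on
  $\alpha(P)$, each set $U\cap L(P)$ is a finite union of sets
  $L(P')$.  Moreover $A^+$ is the union of the sets $L(P)$ for the
  finitely many patterns
  \[
  P=a_1\,\{a_1\}^*\,a_2\,\{a_1,a_2\}^*\cdots a_s\,\{a_1,\ldots,a_s\}^*
  \]
  with $a_1,\ldots,a_s$ distinct.  This proves the first statement.

  Suppose $U_1\supsetneq U_2\supsetneq\cdots$ are closed, and choose
  $v_i\in U_i\setminus U_{i+1}$.  Then $v_i\not\preceq v_j$ for $i<j$.
  A subsequence with strictly increasing lengths is therefore an
  infinite antichain $X$.  Write the closed set generated by $X$ as a
  finite union of sets $L(P)$.  Two distinct words $v,v'\in X$ lie in
  the same $L(P)$.  For large $N$ we then have $v,v'\preceq
  w_N(P)\preceq v''$ for some $v''\in X$, a contradiction.
\end{proof}

\begin{rem}
  The second statement of Theorem \ref{thm:words} is the variant of
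  Higman's Lemma \cite{higman} used in \cite{aichinger,amm}.  The
  first is a variant of Jullien's description \cite{jullien} of the
  sets of words which are closed under taking subsequences.
\end{rem}

\section{Clonoids and their forks}
\label{sec:forks}

In this section we recall the method of \cite{aichinger,am,amm}, which
builds on the representation of subalgebras of powers in
\cite{bimmvw,bd}.  Until the end of \S\ref{sec:main} we assume that
$\bB$ has a Mal'cev term.  In the proof of the main theorem this
assumption enters only through Lemma \ref{lem:forks}.

\begin{dfn}
  \label{dfn:clonoid}
  Let $f:A^m\to B$ and $\rho:[m]\to[n]$.  The function $f^\rho:A^n\to
  B$ given by $f^\rho(x)=f(x\rho)$ is called a \emph{minor} of $f$.
  Thus minors are formed by permuting and identifying variables and by
  adding dummy variables.  A \emph{clonoid from $A$ to $\bB$} is a set
  $C\subseteq\bigcup_{n\in\NN}B^{A^n}$ which is closed under minors,
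  and whose $n$-ary part $C_n$ is closed under the pointwise
  operations of $\bB$ for each $n$.
\end{dfn}

Taking minors commutes with pointwise operations.  Hence the $n$-ary
part of the clonoid generated by a set $S$ of functions is the
subuniverse of $\bB^{A^n}$ generated by the $n$-ary minors of members
of $S$.

\begin{dfn}
  \label{dfn:fork}
  Let $f,g:A^n\to B$ and $w\in A^n$.  We say that $f,g$ have an
  \emph{$(a,b)$-fork at $w$} if $f(w)=a$, $g(w)=b$, and $f(x)=g(x)$
  for all $x<w$.  Given a clonoid $C$, let $\Lambda_{a,b}(C)$ be the
  set of $w\in A^+$ at which some $f,g\in C$ have an $(a,b)$-fork.
\end{dfn}

\begin{lem}
  \label{lem:closed}
  If $\sigma$ is rigid and $f,g$ have an $(a,b)$-fork at $v\sigma$,
  then $f^\sigma,g^\sigma$ have an $(a,b)$-fork at $v$.  In particular
  $\Lambda_{a,b}(C)$ is closed.
\end{lem}

\begin{proof}
  Apply part 1 of Lemma \ref{lem:rigid}.
\end{proof}

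\begin{lem}
  \label{lem:forks}
  For each $A$ there is $m\in\NN$ with the following property.  If
  $C\subseteq D$ are clonoids from $A$ to $\bB$ such that $C_m=D_m$
  and $\Lambda_{a,b}(C)=\Lambda_{a,b}(D)$ for all $a,b\in B$, then
  $C=D$.
\end{lem}

\begin{proof}
  We may take $m=1$.  Let $p$ be a Mal'cev term, and let $g\in D_n$.
  Since $C_1=D_1$, the set $C_n$ is nonempty.  Suppose that $f\in C_n$
  agrees with $g$ at all $x<w$.  Then $f,g\in D$ have a fork at $w$.
  So there are $u,v\in C_n$ which agree at all $x<w$, with $u(w)=f(w)$
  and $v(w)=g(w)$.  The function $p(f,u,v)\in C_n$ agrees with $g$ at
  all $x\le w$.  By induction on $w\in A^n$ we obtain $g\in C_n$.
\end{proof}

\begin{thm}[\cite{am,amm}]
  \label{thm:related}
  For each clonoid $D$ from $A$ to $\bB$ there is $n\in\NN$ such that
  every clonoid $C$ with $C_n\subseteq D_n$ satisfies $C\subseteq D$.
\end{thm}

\begin{proof}
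  Let $D^{(n)}$ be the set of functions all of whose $n$-ary minors
  belong to $D$.  These sets are clonoids, they form a descending
  sequence, and their intersection is $D$.  Let $m$ be as in Lemma
  \ref{lem:forks}.  The finite sets $D^{(n)}_m$ are eventually
  constant, and by Theorem \ref{thm:words} so are the closed sets
  $\Lambda_{a,b}(D^{(n)})$.  By Lemma \ref{lem:forks} the sequence
  itself is eventually constant, so $D=D^{(n)}$ for some $n$.  If
  $C_n\subseteq D_n$, then $C\subseteq D^{(n)}=D$.
\end{proof}

\section{Finite generation by schemes}
\label{sec:schemes}

In this section we show that every clonoid is generated by finitely
many families of functions, each given by a single rule.  It will be
essential that all of the rules are functions on one finite set
$\Ahat$, which does not depend on the clonoid.

\begin{dfn}
  \label{dfn:scheme}
  Let $M=A^d$, where $d=|A|$.
  \begin{enumerate}
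  \item $\Ahat$ is the finite set of nonempty words over the alphabet
    $M$ in which no letter is repeated.  For $y\in M^N$, let $\red
    y\in\Ahat$ be obtained by keeping only the first occurrence of
    each letter.  For $z\in\Ahat$, let $\iota z\in A$ be the first
    coordinate of the first letter of $z$.
  \item A \emph{scheme} is a function $h:\Ahat^{\,r}\to B$, where
    $r\in\NN$.  Its \emph{$N$th instance} is the function $h^{[N]}$ on
    $A^{rNd}=(M^N)^r$ given by
    \[
    h^{[N]}(y^1,\ldots,y^r)=h(\red y^1,\ldots,\red y^r).
    \]
  \item Given a clonoid $C$ from $A$ to $\bB$, let $\Chat$ be the set
    of schemes all of whose instances belong to $C$.
  \end{enumerate}
\end{dfn}

Note that $\red(y\sigma)=\red y$ whenever $\sigma$ is rigid.  Note
also that each $y\in M^N$ can be written as $y=(\red y)\tau$ with
$\tau$ rigid.

\begin{lem}
  \label{lem:hat}
  $\Chat$ is a clonoid from $\Ahat$ to $\bB$.  If $h^{[N]}\in C$ for
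  infinitely many $N$, then $h\in\Chat$.
\end{lem}

\begin{proof}
  The $N$th instance of a minor of $h$ is a minor of $h^{[N]}$, and
  forming $N$th instances commutes with pointwise operations.  This
  gives the first statement.  If $n\le N$, choose a rigid
  $\sigma:[N]\to[n]$.  Then
  \[
  h^{[n]}(y^1,\ldots,y^r)=h^{[N]}(y^1\sigma,\ldots,y^r\sigma),
  \]
  so $h^{[n]}$ is a minor of $h^{[N]}$.  This gives the second.
\end{proof}

Rigid maps $[N]\to[e]$ correspond to partitions of $[N]$ into $e$
blocks.  In this language the \emph{Graham/Rothschild Theorem}
\cite{gr} for partitions reads as follows.  Given $e\le n$ and a
finite set of colors, there is $N$ such that, for every coloring of
the rigid maps $[N]\to[e]$, there is a rigid $\sigma:[N]\to[n]$ for
which all maps $\tau\sigma$, with $\tau:[n]\to[e]$ rigid, have the
same color.

\begin{lem}
  \label{lem:ramsey}
  Given $s\ge0$, $n\in\NN$ and a finite set $\Gamma$, there is $N\ge
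  n$ with the following property.  For every $\chi:(M^N)^s\to\Gamma$
  there are rigid maps $\sigma_1,\ldots,\sigma_s:[N]\to[n]$ such that,
  for $y^1,\ldots,y^s\in M^n$, the value
  $\chi(y^1\sigma_1,\ldots,y^s\sigma_s)$ depends only on $\red
  y^1,\ldots,\red y^s$.
\end{lem}

\begin{proof}
  The case $s=0$ is trivial.  Let $s=1$.  We show by induction on
  $e\le n$ that the conclusion can be achieved for those $y$ with
  $|\red y|\le e$.  For $e=0$ take $N=n$.  Suppose $N'$ works for
  $e-1$.  Choose $N$ by the Graham/Rothschild Theorem for $e$, $N'$
  and the set of colors $\Gamma^{M^e}$.  Given $\chi$, color each
  rigid $\tau:[N]\to[e]$ by the function $z\mapsto\chi(z\tau)$ on
  $M^e$, and let $\sigma':[N]\to[N']$ be the resulting rigid map.  Put
  $\chi'(y)=\chi(y\sigma')$ for $y\in M^{N'}$.  If $|\red y|=e$, then
  $\chi'(y)$ depends only on $\red y$.  Let $\sigma'':[N']\to[n]$ be
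  given by the inductive hypothesis applied to $\chi'$.  Since
  $\red(y\sigma'')=\red y$, the map $\sigma''\sigma'$ works for $e$.

  Now let $s>1$, and use induction on $s$.  Choose $N'$ for $s-1$
  words and the set of colors $\Gamma^{M^n}$.  Then choose $N''$ for
  one word and the set of colors $\Gamma^{(M^{N'})^{s-1}}$.  Let
  $N=\max(N',N'')$, and fix rigid maps $\beta:[N]\to[N']$ and
  $\gamma:[N]\to[N'']$.  Given $\chi$, put
  \[
  \chi'(y^1,\ldots,y^{s-1},y)=\chi(y^1\beta,\ldots,y^{s-1}\beta,y\gamma).
  \]
  By the choice of $N''$ there is a rigid $\tau_s:[N'']\to[n]$ such
  that the value $\chi'(y^1,\ldots,y^{s-1},y\tau_s)$ depends on $y\in
  M^n$ only through $\red y$.  Color each tuple $(y^1,\ldots,y^{s-1})$
  by this function of $y$.  The choice of $N'$ now yields rigid maps
  $\tau_1,\ldots,\tau_{s-1}:[N']\to[n]$.  Take $\sigma_i=\tau_i\beta$
  for $i<s$, and $\sigma_s=\tau_s\gamma$.
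\end{proof}

The next lemma is the crux of the paper.  It says that the forks along
an entire pattern are accounted for by two schemes.

\begin{lem}
  \label{lem:pump}
  Let $C$ be a clonoid, and let $P$ be a pattern with
  $L(P)\subseteq\Lambda_{a,b}(C)$.  Then there are $h,h'\in\Chat$ such
  that $L(P)\subseteq\Lambda_{a,b}(C')$ for every clonoid $C'$
  containing all instances of $h$ and $h'$.
\end{lem}

\begin{proof}
  Let $P$ have $l$ letters and $s$ stars, and write $w_N=w_N(P)$.  We
  denote a word of length $|w_N|$ by $(x,y^1,\ldots,y^s)$, where $x\in
  A^l$ lists its entries at the positions of the letters of $P$, and
  $y^i\in M^N$ is its factor at the position of the $i$th star.  This
  is only a notation, and lexicographic comparisons still refer to the
  original order of the positions.  In the word $w_N$ itself, each
  $y^i$ is a constant word over $M$, namely
  $(u_\Sigma,\ldots,u_\Sigma)$ if the $i$th star is $\Sigma^*$.

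  Fix $n\ge|M|$.  Let $N$ be given by Lemma \ref{lem:ramsey} for $s$,
  $n$ and $\Gamma=(B\times B)^{A^l}$.  Choose $f,g\in C$ with an
  $(a,b)$-fork at $w_N$.  Let $\chi(y^1,\ldots,y^s)$ be the function
  \[
  x\mapsto\bigl(f(x,y^1,\ldots,y^s),\,g(x,y^1,\ldots,y^s)\bigr),
  \]
  and obtain $\sigma_1,\ldots,\sigma_s$ from that lemma.  The
  substitution
  \[
  (x,y^1,\ldots,y^s)\mapsto(x,y^1\sigma_1,\ldots,y^s\sigma_s)
  \]
  has the form $v\mapsto v\sigma$ for a map $\sigma:[|w_N|]\to[|w_n|]$.
  This map preserves the factors corresponding to the terms of $P$.
  Within the $i$th star it sends coordinate $c$ of the $j$th copy of
  $M$ to coordinate $c$ of the $\sigma_i(j)$th copy.  Since each
  $\sigma_i$ is rigid, so is $\sigma$.  Moreover $w_n\sigma=w_N$.  By
  Lemma \ref{lem:closed}, the functions $f_n=f^\sigma$ and
  $g_n=g^\sigma$, which belong to $C$, have an $(a,b)$-fork at $w_n$.
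  By the choice of the $\sigma_i$, there are
  $\varphi,\psi:A^l\times\Ahat^{\,s}\to B$ such that
  \begin{align*}
    f_n(x,y^1,\ldots,y^s)&=\varphi(x,\red y^1,\ldots,\red y^s),\\
    g_n(x,y^1,\ldots,y^s)&=\psi(x,\red y^1,\ldots,\red y^s).
  \end{align*}

  There are only finitely many possible pairs $\varphi,\psi$.  Hence
  one pair serves for all $n$ in an infinite set $J$.  Define a scheme
  \[
  h(z_1,\ldots,z_l,z'_1,\ldots,z'_s)
  =\varphi(\iota z_1,\ldots,\iota z_l,z'_1,\ldots,z'_s),
  \]
  and define $h'$ from $\psi$ in the same way.  For $n\in J$, the
  instance $h^{[n]}$ is obtained from $f_n$ by permuting variables and
  adding dummy variables.  So each of $h^{[n]}$ and $f_n$ is a minor
  of the other, and likewise for $h'^{[n]}$ and $g_n$.  By Lemma
  \ref{lem:hat} we have $h,h'\in\Chat$.  If $C'$ contains all
  instances of $h$ and $h'$, then $f_n,g_n\in C'$ and hence
  $w_n\in\Lambda_{a,b}(C')$ for all $n\in J$.  Lemmas
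  \ref{lem:cofinal} and \ref{lem:closed} now give
  $L(P)\subseteq\Lambda_{a,b}(C')$.
\end{proof}

\begin{thm}
  \label{thm:schemes}
  For every clonoid $C$ from $A$ to $\bB$ there is a finite set
  $H\subseteq\Chat$ such that $C$ is generated by the instances of the
  members of $H$.
\end{thm}

\begin{proof}
  Let $m$ be as in Lemma \ref{lem:forks}.  For each $f\in C_m$, put
  into $H$ the scheme $(z_1,\ldots,z_m)\mapsto f(\iota
  z_1,\ldots,\iota z_m)$.  Each of its instances is $f$ with dummy
  variables added, so it belongs to $\Chat$.  Next, by Theorem
  \ref{thm:words}, write each $\Lambda_{a,b}(C)$ as a finite union of
  sets $L(P)$.  For each of these sets, put into $H$ the two schemes
  given by Lemma \ref{lem:pump}.  Let $C'\subseteq C$ be the clonoid
  generated by the instances of the members of $H$.  Then $C'_m=C_m$,
  and $\Lambda_{a,b}(C')=\Lambda_{a,b}(C)$ for all $a,b$.  By Lemma
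  \ref{lem:forks} we have $C'=C$.
\end{proof}

\section{Antichains of clones}
\label{sec:main}

In this section we prove the main theorem.  The point is to apply
Theorem \ref{thm:schemes} with source $A$ and Theorem
\ref{thm:related} with source $\Ahat$.

\begin{thm}
  \label{thm:main}
  Let $A$ be a finite set, and let $\bB$ be a finite algebra with a
  Mal'cev term.  Then the clonoids from $A$ to $\bB$ are well
  partially ordered by inclusion.
\end{thm}

\begin{proof}
  Let $C^1,C^2,\ldots$ be clonoids from $A$ to $\bB$, and let $E^j$ be
  the clonoid of schemes $\widehat{C^j}$.  For each $n$ there are only
  finitely many possibilities for the $n$-ary part $E^j_n$.  A
  diagonal argument gives an infinite $J\subseteq\NN$ and sets $D_n$
  such that, for each $n$, we have $E^j_n=D_n$ for all but finitely
  many $j\in J$.  Each closure condition in Definition
  \ref{dfn:clonoid} involves at most two arities, so $D=\bigcup_nD_n$
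  is a clonoid from $\Ahat$ to $\bB$.

  Let $n$ be given by Theorem \ref{thm:related} for $D$, and choose
  $i\in J$ with $E^i_n=D_n$.  Then $E^i\subseteq D$.  By Theorem
  \ref{thm:schemes}, $C^i$ is generated by the instances of a finite
  set of schemes $H\subseteq E^i\subseteq D$.  Since $H$ is finite, we
  have $H\subseteq E^j$ for all sufficiently large $j\in J$.  Choose
  such a $j>i$.  Then $C^j$ contains all instances of the members of
  $H$, and therefore $C^i\subseteq C^j$.
\end{proof}

\begin{cor}
  \label{cor:clones}
  The Mal'cev clones on a finite set $A$ are well partially ordered by
  inclusion.  In particular, there is no infinite antichain of them.
\end{cor}

\begin{proof}
  There are only finitely many ternary operations on $A$.  So any
  infinite sequence of Mal'cev clones has an infinite subsequence
  whose terms contain the same Mal'cev operation $p$.  These terms are
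  clonoids from $A$ to the algebra $(A,p)$, and Theorem \ref{thm:main}
  applies.
\end{proof}

Thus every set of Mal'cev clones on $A$ has only finitely many minimal
members.  For example, only finitely many of them are minimal among
those which are not finitely generated.

Aichinger and Mayr \cite{am} proved the ascending chain condition for
the subvarieties of a finitely generated variety with a Mal'cev term,
by coding equational theories as clonoids.  Their coding now gives
more.

\begin{cor}
  \label{cor:varieties}
  Let $\calV$ be the variety generated by a finite algebra $\bB$ with
  a Mal'cev term.  Then the subvarieties of $\calV$ are well partially
  ordered by reverse inclusion.
\end{cor}

\begin{proof}
  Given a subvariety $\calW$, let $\Th(\calW)$ consist of the
  functions $B^n\to B^2$ of the form $x\mapsto(s^{\bB}(x),t^{\bB}(x))$,
  where $s\approx t$ is an identity of $\calW$ in $n$ variables.  This
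  is a clonoid from $B$ to $\bB^2$.  Two terms which define the same
  operation of $\bB$ are equal throughout $\calV$.  Hence
  $\Th(\calW)\subseteq\Th(\calW')$ if and only if
  $\calW\supseteq\calW'$.  Now apply Theorem \ref{thm:main}.
\end{proof}

Our next application concerns generic representations.  The ascending
chain condition in this setting was conjectured by Lannes and Schwartz
and proved by Putman, Sam and Snowden \cite{ps,ss}.

\begin{cor}
  \label{cor:functors}
  Let $\FF$ and $K$ be finite fields, and let $F$ be a finitely
  generated functor from finite-dimensional $\FF$-vector spaces to
  $K$-vector spaces.  Then the subfunctors of $F$ are well partially
  ordered by reverse inclusion.
\end{cor}

\begin{proof}
  For some $n$ and $s$, $F$ is a quotient of the functor $V\mapsto
  K[V^n]^s$, where $K[X]$ denotes the vector space with basis $X$.  So
  we may assume that $F$ is this functor.  Put $A=\FF^n$ and identify
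  $(\FF^m)^n$ with $A^m$.  The dual of $F(\FF^m)$ is then the space of
  functions $A^m\to K^s$.  Given a subfunctor $G$, let $G^\perp_m$ be
  the annihilator of $G(\FF^m)$.  For $\rho:[m]\to[m']$, the map
  $x\mapsto x\rho$ from $A^{m'}$ to $A^m$ is induced by a linear map
  $\FF^{m'}\to\FF^m$.  So $G^\perp$ is a clonoid from $A$ to the
  vector space $K^s$, which has the Mal'cev term $x-y+z$.  Finally,
  $G^\perp\subseteq G'^\perp$ if and only if $G\supseteq G'$, because
  every finite-dimensional space is a retract of some $\FF^m$ with
  $m\ge1$.
\end{proof}

\begin{rem}
  \label{rem:young}
  Theorem \ref{thm:main} contains the well partial ordering of Young
  diagrams, and also Maclagan's theorem \cite{maclagan} on antichains
  of monomial ideals.  Let $A=\{0,1\}^r$ and $\bB=(\ZZ/2\ZZ,+)$, and
  let $x_{i,c}$ denote the $c$th coordinate of the $i$th variable.
  Given $Y\subseteq\NN^r$ which is downwardly closed in the
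  coordinatewise ordering, let $C(Y)_n$ be spanned by the functions
  \[
  \prod_{c=1}^r\ \prod_{i\in S_c}x_{i,c}\,,\qquad
  S_1,\ldots,S_r\subseteq[n],\quad(|S_1|,\ldots,|S_r|)\in Y.
  \]
  Then $C(Y)$ is a clonoid.  Since distinct squarefree monomials are
  linearly independent as functions, $Y\mapsto C(Y)$ is an order
  embedding.  Young diagrams are the nonempty finite sets $Y$ for
  $r=2$.
\end{rem}

\section{Weakening the Mal'cev condition}
\label{sec:edge}

In this section we determine exactly which finite algebras satisfy the
conclusion of Theorem \ref{thm:main}.

\begin{dfn}[\cite{bimmvw}]
  \label{dfn:edge}
  Let $k\ge2$.  An operation $t$ of arity $k+1$ is a \emph{$k$-edge
    operation} if
  \[
  t(y,y,x,x,\ldots,x)=t(y,x,y,x,\ldots,x)=x,
  \]
  and $t(x,\ldots,x,y,x,\ldots,x)=x$ whenever the single $y$ is in one
  of the places $4,\ldots,k+1$.  A \emph{cube operation} is an
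  operation $c$ satisfying a finite list of identities
  $c(z_1,\ldots,z_s)=x$, with all $z_j\in\{x,y\}$, such that each
  place is occupied by $y$ in at least one of the identities.  An
  \emph{edge term} or \emph{cube term} of $\bB$ is a term defining
  such an operation.
\end{dfn}

A $2$-edge operation is a Mal'cev operation with its first two
variables interchanged.  We shall use the theorem of \cite{bimmvw}
that an algebra has a cube term if and only if it has a $k$-edge term
for some $k$.  The next lemma is also known \cite{amm,bimmvw}.

\begin{lem}
  \label{lem:edge}
  If $\bB$ has a $k$-edge term $t$, then Lemma \ref{lem:forks} holds
  for $\bB$ with $m=|A|^{k-1}$.
\end{lem}

\begin{proof}
  Let $C\subseteq D$ be as in Lemma \ref{lem:forks}, and let $g\in
  D_n$.  We first show that $g$ agrees with a member of $C_n$ at any
  given points $x^1,\ldots,x^{k-1}\in A^n$.  Identify $[m]$ with
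  $A^{k-1}$, and define $\rho:[n]\to[m]$ by
  $\rho(i)=(x^1(i),\ldots,x^{k-1}(i))$.  Choose $\lambda:[m]\to[n]$
  with $\rho\lambda\rho=\rho$.  Then $x^j\lambda\rho=x^j$ for all $j$.
  Since $g^\rho\in D_m=C_m$, the function $x\mapsto g(x\lambda\rho)$
  lies in $C_n$, and it has the required values.

  As in Lemma \ref{lem:forks} we now use induction on $w\in A^n$.
  Suppose that $f\in C_n$ agrees with $g$ at all $x<w$.  The
  hypothesis on forks gives $u,v\in C_n$ which agree at all $x<w$,
  with $u(w)=g(w)$ and $v(w)=f(w)$.  We show by induction on $|T|$
  that, for each $T\subseteq\{x\mid x<w\}$, some member of $C_n$
  agrees with $g$ on $T\cup\{w\}$.  For $|T|\le k-2$ this was proved
  above.  Otherwise choose distinct $x^1,\ldots,x^{k-1}\in T$, and let
  $c_j\in C_n$ agree with $g$ on $(T\setminus\{x^j\})\cup\{w\}$.  Put
  \begin{align*}
    e&=t(u,v,c_1,c_1,\ldots,c_1),\\
    e'&=t(c_1,f,c_1,c_2,\ldots,c_{k-1}),\\
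    c&=t(e,e',c_1,c_2,\ldots,c_{k-1}).
  \end{align*}
  On $T$ the edge identities give $e=c_1$ and $e'=g=f$, hence
  $c=e'=g$.  At $w$, both $e$ and $e'$ take the value
  $t(g(w),f(w),g(w),\ldots,g(w))$, so the first edge identity gives
  $c(w)=g(w)$.  Thus $c\in C_n$ agrees with $g$ on $T\cup\{w\}$, and
  both inductions are complete.
\end{proof}

The following construction is of the same type as those in
\cite{sparks,ym}.  Sparks \cite{sparks} obtained continuum many
clonoids for idempotent algebras without a cube term.

\begin{lem}
  \label{lem:nocube}
  Suppose that $\bB$ has no cube term, and let $A=\{0,1\}\times
  B\times B$.  Then the power set of $\NN$ embeds into the ordered set
  of clonoids from $A$ to $\bB$.
\end{lem}

\begin{proof}
  For $n\ge2$ define $f_n:A^n\to B$ by
  \[
  f_n((z_1,a_1,b_1),\ldots,(z_n,a_n,b_n))=
  \begin{cases}
    a_1&\text{if exactly one $z_i$ equals $1$,}\\
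    b_1&\text{otherwise.}
  \end{cases}
  \]
  It suffices to show that $f_n$ is not in the clonoid generated by
  the $f_m$ with $m\ne n$.  If it were, we would have
  $f_n=c(g_1,\ldots,g_s)$ for a term $c$ and minors
  $g_j=f_{m_j}^{\rho_j}$, where $\rho_j:[m_j]\to[n]$ and $m_j\ne n$.
  Given $i\in[n]$ and $a,b\in B$, evaluate this equation at the word
  whose $i$th entry is $(1,a,b)$ and whose other entries are
  $(0,a,b)$.  The value of $f_n$ is $a$.  The value of $g_j$ is $a$ if
  $|\rho_j^{-1}(i)|=1$, and $b$ otherwise.  So we obtain $n$
  identities for $c$ of the form in Definition \ref{dfn:edge}.  No
  $\rho_j$ is a bijection, so for each $j$ some $i$ has
  $|\rho_j^{-1}(i)|\ne1$.  Thus $c$ is a cube term, a contradiction.
\end{proof}

\begin{thm}
  \label{thm:edge}
  For a finite algebra $\bB$ the following are equivalent.
  \begin{enumerate}
  \item $\bB$ has an edge term.
  \item For every finite $A$, the clonoids from $A$ to $\bB$ are well
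    partially ordered by inclusion.
  \item For every finite $A$, there is no infinite antichain of
    clonoids from $A$ to $\bB$.
  \item For every finite $A$, there is no infinite descending chain of
    clonoids from $A$ to $\bB$.
  \end{enumerate}
\end{thm}

\begin{proof}
  Assume 1.  With Lemma \ref{lem:edge} in place of Lemma
  \ref{lem:forks}, the proofs of Theorems \ref{thm:related},
  \ref{thm:schemes} and \ref{thm:main} go through unchanged.  This
  gives 2, and 2 implies 3 and 4.  If 1 fails, then $\bB$ has no cube
  term, so 3 and 4 fail by Lemma \ref{lem:nocube}.
\end{proof}

\begin{cor}
  \label{cor:edge}
  For each finite $A$ and each $k\ge2$, the clones on $A$ containing a
  $k$-edge operation are well partially ordered by inclusion.  The
  subvarieties of the variety generated by a finite algebra with an
  edge term are well partially ordered by reverse inclusion.
\end{cor}

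\begin{proof}
  Repeat the proofs of Corollaries \ref{cor:clones} and
  \ref{cor:varieties}, using Theorem \ref{thm:edge}.
\end{proof}

\begin{rem}
  In Corollary \ref{cor:edge} it is necessary to fix $k$.  For $n\ge2$
  let $O_n$ be the clone of Boolean operations preserving the relation
  $\{0,1\}^n\setminus\{(0,\ldots,0)\}$.  These clones form a strictly
  descending chain, and $O_n$ contains a near unanimity operation of
  arity $n+1$ (see \cite{lau}).  Let $Z_n$ be as in
  \S\ref{sec:intro}.  After adding dummy variables, we find an
  $(n+1)$-edge operation in both $O_n$ and $Z_n$.  Pairs of operations
  of equal arity from $O_n$ and $Z_n$ act coordinatewise on
  $\{0,1\}\times\ZZ/4\ZZ$ and form a clone with an edge operation.  As
  $n$ varies, these clones form an infinite antichain.
\end{rem}

\section{Two questions}
\label{sec:future}

In this section we mention two matters which our method does not
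settle.

The antichain condition in \cite[Theorem 6.1]{hs} is deduced from the
stronger statement that the ideals in question are better partially
ordered.  The compactness argument in Theorem \ref{thm:main} yields
only a well partial ordering.  We do not know whether the Mal'cev
clones on a finite set are better partially ordered by inclusion.

The embedding in Remark \ref{rem:young} is recursive.  Therefore, by
\cite[Theorem 2.3]{hs}, Theorem \ref{thm:main} implies over
$\mathsf{RCA}_0$ that $\omega^\omega$ is well ordered.  Our proof uses
more than this, since it involves both a form of Higman's Lemma and
the extraction of a convergent subsequence.  What is the exact
strength of Theorem \ref{thm:main} in the sense of reverse
mathematics?

\phantomsection
\end{document}
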